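\documentclass[leqno,12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition-lemma}[theorem]{Definition-Lemma}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\widim}{\mathrm{Widim}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\detp}{\operatorname{det}_{+}}

\begin{document}

\title{Brody maps in several variables and mean dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the mean dimension of the space of $1$-Lipschitz holomorphic maps from $\C^n$ to $\C P^N$ for all $n$ and $N$. The case $n=1$ is due to Matsuo--Tsukamoto and Tsukamoto. Our formula is a special case of one that holds for every compact toric manifold with any Hermitian metric. We also prove that a Brody curve in the Riemann sphere has energy density at most $2/3$. This places the mean dimension of the space of these curves between $2.46$ and $8/3$.
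\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $X$ be a compact Hermitian manifold. A holomorphic map $f:\C^n\to X$ is a \emph{Brody map} if the operator norm $|df|$ of its differential is at most $1$ everywhere. For $n=1$ these are the Brody curves. With the compact-open topology, the Brody maps form a compact metrizable space $\M_n(X)$, on which $\C^n$ acts by translations. Our subject is the mean dimension $\dim(\M_n(X):\C^n)$, an invariant due to Gromov \cite{Gromov} that is recalled in Section \ref{subsec: mdim}.

Give $\C P^N$ the Fubini--Study form $\omega$ for which a line has area $1$. Put $Q_R=[0,R]^{2n}\subset\C^n$. The \emph{energy density} of $f\in\M_n(\C P^N)$ is
\[ \rho(f):=\lim_{R\to\infty}\frac{1}{R^{2n}}\sup_{a\in\C^n}\int_{a+Q_R}\frac{f^*\omega^n}{n!}. \]
The limit exists by subadditivity. Let $\rho_n(\C P^N)$ be the supremum of $\rho(f)$ over $\M_n(\C P^N)$.

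For $n=1$, Matsuo and Tsukamoto \cite[Theorem 1.1]{MT} proved
\[ 2(N+1)\rho_1(\C P^N)\le\dim(\M_1(\C P^N):\C)\le 4N\rho_1(\C P^N). \]
(Their upper bound is stated with a variant of $\rho_1$, which has the same value by \cite{T-remark}.) Tsukamoto \cite{T-Invent} then showed that the first inequality is an equality, and in \cite{T-random} he refined this result for invariant measures. These proofs glue rational curves to a Brody curve in order to make it non-degenerate, a construction special to one variable. To our knowledge no exact formula was known for maps $\C^n\to\C P^N$ with $2\le n\le N$. Our first result covers all dimensions.

\begin{theorem}\label{thm: projective}
For all $n,N\ge1$,
\[ \dim(\M_n(\C P^N):\C^n)=2(N+1)\rho_n(\C P^N). \]
\end{theorem}

This will follow from a formula for all compact toric manifolds, Theorem \ref{thm: toric} below, which is new already for $n=1$.

The second result concerns the value of the mean dimension in the basic case $n=N=1$. The best bounds we know of in the literature are
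\[ 0.61501\ldots\le\rho_1(\C P^1)\le1-10^{-100}; \]
see \cite[Section 2.2]{MT}. The lower bound comes from an elliptic function \cite{T-deformation}, and the upper bound from \cite{T-packing}.

\begin{theorem}\label{thm: two thirds}
$\rho_1(\C P^1)\le 2/3$.
\end{theorem}

\begin{corollary}
$2.46<\dim(\M_1(\C P^1):\C)\le 8/3$.
\end{corollary}

The exact value of $\rho_1(\C P^1)$ is not determined here.

\subsection{Regular Brody maps}
Let $X$ be a compact toric manifold with an arbitrary Hermitian metric, and let $D_1,\dots,D_m$ be its torus-invariant prime divisors. Let $\theta_i$ be the Chern form of a smooth Hermitian metric on $\mathcal{O}(D_i)$. We identify a real $(1,1)$-form $\frac{\sqrt{-1}}{2}\sum H_{jk}\,dz_j\wedge d\bar z_k$ on $\C^n$ with the Hermitian matrix valued function $H=(H_{jk})$. The whole argument rests on the following notion.

\begin{definition-lemma}
A map $f\in\M_n(X)$ is \emph{regular} if, for each $i$, the matrix function $z\mapsto(f^*\theta_i)(Rz)$ converges in the sense of distributions, as $R\to\infty$, to a constant matrix $H_i(f)$. Neither this property nor the matrix $H_i(f)$ depends on the choice of $\theta_i$.
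\end{definition-lemma}

\begin{proof}
Another choice changes $\theta_i$ by $\sqrt{-1}\partial\bar\partial u$ with $u\in\mathcal{C}^\infty(X)$. The functions $R^{-2}u(f(Rz))$ tend to zero uniformly.
\end{proof}

For a Hermitian matrix $H$, put $\detp H=\det H$ if $H$ is positive definite, and $\detp H=0$ otherwise. Define
\[ \sigma(f):=\sum_{i=1}^m\detp H_i(f),\qquad \sigma_n(X):=\sup\{\sigma(f)\mid f\in\M_n(X)\text{ is regular}\}. \]

\begin{theorem}\label{thm: toric}
For every compact toric manifold $X$ with a Hermitian metric and every $n\ge1$,
\[ \dim(\M_n(X):\C^n)=2\sigma_n(X). \]
The upper and lower metric mean dimensions have the same value.
\end{theorem}

\begin{example}
(1) We have $\rho_n(\C P^N)=0$ for $N<n$. For $N\ge n$ it is positive, since an abelian $n$-fold has a finite map onto $\C P^n$. If $f$ is a Brody curve, the Segre product of $f(z_1),\dots,f(z_n)$ is a Brody map of energy density $\rho(f)^n$. Since $\rho_1(\C P^N)\to1$ by \cite{T-packing}, the mean dimension in Theorem \ref{thm: projective} is asymptotic to $2N$ as $N\to\infty$, for each fixed $n$.

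(2) When $n=1$, the Riemann--Roch formula suggests replacing $\sigma(f)$ by $\sum_iH_i(f)$, the mean of $f^*c_1(X)$. This gives a wrong answer in general. Let $X\subset\C P^1\times\C P^2$ be the blow-up of a point of $\C P^2$, with the metric $t\omega_{\C P^1}+\omega_{\C P^2}$. Let $a,b$ be the means of the pull-backs of $\omega_{\C P^1},\omega_{\C P^2}$ by a regular curve. The numbers $H_i(f)$ are $a,a,b,b-a$, so their sum is $a+2b\le\rho_1(\C P^1)/t+2$. But curves in the exceptional divisor show that $\sigma_1(X)\ge2\rho_1(\C P^1)/t$, which is larger for small $t$.
\end{example}

The two halves of Theorem \ref{thm: toric} are proved separately. The first says that every regular map, degenerate or not, has the expected number of deformations.

\begin{theorem}\label{thm: lower}
If $f\in\M_n(X)$ is regular and $\sup|df|<1$, then $\dim(\M_n(X):\C^n)\ge2\sigma(f)$.
\end{theorem}

\begin{theorem}\label{thm: upper}
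The upper metric mean dimension of $\M_n(X)$ is at most $2\sigma_n(X)$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm: toric} and \ref{thm: projective}, assuming Theorems \ref{thm: lower} and \ref{thm: upper}]
If $f$ is regular and $0<c<1$, then $f(cz)$ is regular, and its invariant $\sigma$ equals $c^{2n}\sigma(f)$. Apply Theorem \ref{thm: lower} to it, let $c\to1$, and take the supremum over $f$. This gives $\dim(\M_n(X):\C^n)\ge2\sigma_n(X)$. Theorem \ref{thm: upper} and the inequality \eqref{eq: LW} below complete the proof of Theorem \ref{thm: toric}. Finally, $\sigma_n(\C P^N)=(N+1)\rho_n(\C P^N)$ by Lemma \ref{lem: energy}.
\end{proof}

At large scales a regular map defines line bundles of almost constant curvature, and their sections can be counted with polynomials. This replaces both the gluing and the nonlinear deformation theory of \cite{MT,T-Invent}.

Several ingredients come from earlier work. Bounding the mean dimension of Brody curves through metric mean dimension is Tsukamoto's idea \cite{T-Invent}, and invariant measures on Brody curves are studied in \cite{T-random}. Da Costa \cite{Costa} deformed elliptic curves by adding bounded sections to their homogeneous coordinates. Quadratic rescaling of potentials was used for Brody curves by Da Costa and Duval \cite{CD}. The localization of weighted polynomials is a classical principle \cite{MS}, and so is Siegel's method of counting sections by their jets. The quantity $\detp$ appears in Demailly's Morse inequalities \cite{Demailly} and in density theorems for Fock spaces \cite{Lindholm}. Section \ref{sec: sphere} uses, in an integrated form, Ahlfors' comparison with a function of the distance to the branch points \cite{Ahlfors}; see \cite{Minda} for the spherical case.

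\section{Some preliminaries}

Throughout Sections 2--5 we write $\M=\M_n(X)$. The letter $C$ denotes constants depending only on $n$ and the fixed data on $X$. Balls $B_r(a)$ and cubes are closed, cubes are parallel to the axes, and $\Omega^\ell$ is the closed $\ell$-neighborhood of $\Omega\subset\C^n$.

\subsection{Review of mean dimension}\label{subsec: mdim}
Let $(Y,d)$ be a compact metric space and $\eta>0$. We write $\widim_\eta(Y,d)$ for the least dimension of a polyhedron that receives a continuous map from $Y$ whose fibers have diameter at most $\eta$. We write $\#(Y,d,\eta)$ for the least number of sets of diameter at most $\eta$ that cover $Y$. For the closed ball $B$ of radius $\delta$ in a finite dimensional normed space $V$, Gromov \cite[p.~333]{Gromov} showed that
\begin{equation}\label{eq: ball}
\widim_\eta(B,\norm{\cdot})=\dim_\R V\qquad(0<\eta<\delta).
\end{equation}

For $f,g\in\M$ put $d_\Omega(f,g)=\sup_{z\in\Omega}d(f(z),g(z))$. By the identity theorem, $d_{Q_1}$ is a metric on $\M$ that defines its topology. The mean dimension and the entropy at scale $\eta$ are
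\begin{align*}
\dim(\M:\C^n)&=\lim_{\eta\to0}\lim_{R\to\infty}R^{-2n}\,\widim_\eta(\M,d_{Q_R}),\\
\mathcal{S}(\eta)&=\lim_{R\to\infty}R^{-2n}\log\#(\M,d_{Q_R},\eta).
\end{align*}
The upper and lower metric mean dimensions (for the metric $d_{Q_1}$) are the upper and lower limits of $\mathcal{S}(\eta)/|\log\eta|$ as $\eta\to0$. The theorem of Lindenstrauss and Weiss \cite[Theorem 4.2]{LW}, which holds for amenable groups (compare \cite[Section 2.1]{T-Invent}), states that
\begin{equation}\label{eq: LW}
\dim(\M:\C^n)\le\liminf_{\eta\to0}\mathcal{S}(\eta)/|\log\eta|.
\end{equation}
Tiling a large cube by translates of $Q_R$ gives
\begin{equation}\label{eq: tiling}
\mathcal{S}(\eta)\le R^{-2n}\log\#(\M,d_{Q_R},\eta)\qquad\text{for every }R>0.
\end{equation}

\subsection{Weights}
For a smooth real function $\varphi$ on a domain in $\C^n$ and a Hermitian matrix $H$, put
\[ H_\varphi=\frac2\pi\left(\frac{\partial^2\varphi}{\partial z_j\partial\bar z_k}\right),\qquad q_H(z)=\frac\pi2\sum H_{jk}z_j\bar z_k. \]
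Thus $H_\varphi$ is the matrix of $\frac{\sqrt{-1}}{\pi}\partial\bar\partial\varphi$, and $H_{q_H}=H$. Note that $q_H(z)-q_H(z-a)$ is the real part of an affine holomorphic function of $z$.

\begin{lemma}\label{lem: potential}
If $\varphi$ is smooth near $B_{2R}(a)$, there is a holomorphic function $h$ near $B_R(a)$ with $|\varphi-\re h|\le CR^2\sup_{B_{2R}(a)}|H_\varphi|$ on $B_R(a)$.
\end{lemma}

\begin{proof}
By scaling we may take $R=1$. The Poincar\'e lemma gives a real $1$-form $\beta$ with $d\beta=\sqrt{-1}\partial\bar\partial\varphi$ and $|\beta|\le C\sup|H_\varphi|$. Its $(0,1)$-part is $\bar\partial$-closed. By H\"ormander's $L^2$ estimate \cite[Chapter IV]{Hormander} and the interior estimate for $\bar\partial$, we can solve $\bar\partial u=\beta^{0,1}$ on the open ball of radius $2$, with $|u|\le C\sup|\beta|$ on $B_1(a)$. Then $\varphi-2\operatorname{Im}u$ is pluriharmonic, so it equals $\re h$ for a holomorphic $h$.
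\end{proof}

We call a smooth function $\varphi:\C^n\to\R$ a \emph{regular weight with mean $H$} if $H_\varphi$ is bounded and $H_\varphi(Rz)\to H$ in the sense of distributions as $R\to\infty$.

\begin{lemma}\label{lem: quadratic}
Let $\varphi$ be a regular weight with mean $H$, let $\Omega\subset\C^n$ be compact, and let $\delta>0$. For all large $R$ there is a holomorphic function $h$ near $R\Omega$ with $|\varphi-\re h-q_H|\le\delta R^2$ on $R\Omega$.
\end{lemma}

\begin{proof}
We may assume $\Omega=B_1(0)$. The functions $u_R(z)=R^{-2}\varphi(Rz)-q_H(z)$ have uniformly bounded $H_{u_R}$, and $H_{u_R}\to0$ weakly. By Lemma \ref{lem: potential}, they become uniformly bounded on $B_3(0)$ after subtracting pluriharmonic functions. Their Laplacians are bounded, so they are then equicontinuous on $B_2(0)$. Every limit as $R\to\infty$ is pluriharmonic in the interior of $B_2(0)$. Hence the uniform distance on $B_1(0)$ from $u_R$ to the functions $\re h$ tends to zero.
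\end{proof}

Fix a positive definite matrix $H'$ and put $E(r)=\{q_{H'}\le r^2/2\}$. This ellipsoid has volume $r^{2n}/(n!\det H')$. Hence, as $r\to\infty$,
\begin{equation}\label{eq: count}
\dim_\C\{\text{polynomials of degree}\le r^2\}=(1+o(1))\det H'\cdot\vol E(r).
\end{equation}
Put $I(t)=(t^2-1)/2-\log t$. This function decreases on $(0,1]$, vanishes at $1$, and increases on $[1,\infty)$.

\begin{lemma}\label{lem: Schwarz}
Let $z\in\partial E(tr)$. The inequality
\[ |s(z)|e^{-q_H(z)}\le e^{-r^2I(t)}\sup_{\partial E(r)}|s|e^{-q_H} \]
holds in each of the following cases.

\noindent(i) $t\le1$, $H\le H'$, and $s$ is holomorphic near $E(r)$ and vanishes to order at least $r^2$ at $0$.

\noindent(ii) $t\ge1$, $H=H'$, and $s$ is a polynomial of degree at most $r^2$.
\end{lemma}

\begin{proof}
Put $w=z/t$. The maximum principle on the line $\C w$, applied inside or outside the unit circle, gives $|s(z)|\le t^{r^2}\max_{|\zeta|=1}|s(\zeta w)|$. For $|\zeta|=1$ we have $q_H(\zeta w)-q_H(z)=(1-t^2)q_H(w)\le(1-t^2)r^2/2$ in both cases.
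\end{proof}

\subsection{Homogeneous coordinates}
We use the quotient description of $X$ \cite{Cox}. There are a subtorus $\T\subset(\C^*)^m$ and a $\T$-invariant open set $U\subset\C^m$ such that $X=U/\T$, the map $x\mapsto[x]$ is a holomorphic principal $\T$-bundle, and $D_i=\{x_i=0\}$. The Lie algebra $\mathfrak{t}\subset\C^m$ of $\T$ is the complexification of $\mathfrak{t}_\R=\mathfrak{t}\cap\R^m$. A partition of unity on $X$ gives a smooth proper map $\psi=(\psi_1,\dots,\psi_m):U\to\mathfrak{t}_\R$ with
\[ \psi(e^hx)=\psi(x)+\re h\qquad(h\in\mathfrak{t}). \]
We take for $\theta_i$ the form on $X$ that pulls back to $\frac{\sqrt{-1}}{\pi}\partial\bar\partial\psi_i$. For $\C P^N$ we have $m=N+1$, and we may take $\psi_i(x)=\log|x|$ and $\theta_i=\omega$.

We use the maximum norm on $\R^m$. For $x\in U$ and $v\in\C^m$ put
\[ |v|_x=\max_i|v_i|e^{-\psi_i(x)}. \]
This is invariant under the simultaneous action of $\T$ on $x$ and $v$. Every orbit meets the compact set $\psi^{-1}(0)$. Therefore $|x|_x\le C$, and there is $\delta_0>0$ such that
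\begin{align}
|v|_x\le\delta_0\ &\Longrightarrow\ x+v\in U\text{ and }|\psi(x+v)-\psi(x)|\le1,\label{eq: T1}\\
|\psi(x)-\psi(y)|\le2\ &\Longrightarrow\ d([x],[y])\le C|x-y|_x.\label{eq: T2}
\end{align}

Holomorphic line bundles on $\C^n$ are trivial, so every $f\in\M$ has a holomorphic lift $F:\C^n\to U$. The functions $\varphi_i=\psi_i\circ F$ satisfy $H_{\varphi_i}=f^*\theta_i$, which is bounded by $C$. If $f$ is regular, then $\varphi_i$ is a regular weight with mean $H_i(f)$.

Working in a basis of $\mathfrak{t}_\R$, we can apply Lemma \ref{lem: potential} to $\mathfrak{t}_\R$-valued functions and get $\mathfrak{t}$-valued $h$. In particular, for every ball $B_r(a)$ there is a holomorphic $\mathfrak{t}$-valued $h$ near it with
\begin{equation}\label{eq: gauge}
|\psi(e^{-h}F)|\le Cr^2\quad\text{on }B_r(a).
\end{equation}
So the lift $e^{-h}F$ maps $B_r(a)$ into a compact subset of $U$ that depends only on $r$.

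\subsection{Invariant measures and energy density}

\begin{lemma}\label{lem: ergodic}
For every translation invariant probability measure $\mu$ on $\M$, $\mu$-almost every map is regular.
\end{lemma}

\begin{proof}
Apply the pointwise ergodic theorem for $\R^{2n}$-actions \cite[Chapter 6]{Krengel} to the continuous function $f\mapsto(f^*\theta_i)(0)$. For almost every $f$, the averages of $f^*\theta_i$ over $RP$ converge as $R\to\infty$ for all rational boxes $P$ with a vertex at $0$, and the limit does not depend on $P$. By inclusion--exclusion the same holds for all rational boxes. Since $f^*\theta_i$ is bounded, $f$ is regular.
\end{proof}

For $f\in\M$ and a cube $\Lambda$, let $\mu_{f,\Lambda}$ be the image of the normalized Lebesgue measure on $\Lambda$ under $a\mapsto f(\cdot+a)$. Any weak limit of such measures, along cubes whose sides tend to infinity, is invariant.

\begin{lemma}\label{lem: energy}
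$\sigma_n(\C P^N)=(N+1)\rho_n(\C P^N)$.
\end{lemma}

\begin{proof}
Let $e_g=\det(g^*\omega)$ be the density of $g^*\omega^n/n!$. Suppose $g$ is regular. All $H_i(g)$ equal one semipositive matrix $H(g)$, so $\sigma(g)=(N+1)\det H(g)$. By Lemma \ref{lem: quadratic}, the matrix functions $(g^*\omega)(Rz)$ have plurisubharmonic potentials that converge to $q_{H(g)}$ uniformly near $Q_1$. The Monge--Amp\`ere operator is weakly continuous under uniform convergence \cite{BT}, and $e_g$ is bounded. Hence
\begin{equation}\label{eq: MA}
R^{-2n}\int_{Q_R}e_g\longrightarrow\det H(g).
\end{equation}
In particular $\det H(g)\le\rho(g)$, which proves one inequality.

Conversely, let $f$ be any Brody map. Choose cubes $\Lambda_k$, with sides tending to infinity, over which the averages of $e_f$ tend to $\rho(f)$. A weak limit $\mu$ of $\mu_{f,\Lambda_k}$ is invariant and satisfies $\int e_g(0)\,d\mu(g)=\rho(f)$. By invariance, Lemma \ref{lem: ergodic} and \eqref{eq: MA}, we get $\int\det H(g)\,d\mu(g)=\rho(f)$. So some regular $g$ has $\det H(g)\ge\rho(f)$.
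\end{proof}

\section{Proof of Theorem \ref{thm: lower}}

We deform a lift $F$ to $F+S$, where $S$ is bounded with respect to $|\cdot|_F$. The first proposition below supplies many such $S$; its proof occupies Section \ref{sec: entire}. The second shows that different $S$ give visibly different maps.

\begin{proposition}\label{prop: entire}
Let $\varphi$ be a regular weight with positive definite mean $H$, and let $0<\varepsilon<1$. For all large $R$ there is a finite dimensional complex vector space $V$ of entire functions on $\C^n$ such that

\noindent(i) $\dim_\C V\ge(1-\varepsilon)\det H\cdot R^{2n}$;

\noindent(ii) $\sup_{\C^n}|s|e^{-\varphi}\le2\sup_{Q_R}|s|e^{-\varphi}$ for all $s\in V$.
\end{proposition}

\begin{proposition}\label{prop: rigidity}
For all $L,\tau>0$ there are $\eta,\ell>0$ with the following property. Let $F,F':\C^n\to U$ be lifts of $f,f'\in\M$ with $|\psi(F)-\psi(F')|\le2$ on $\C^n$, and let $a\in\C^n$. If $F=F'$ at some point of $B_L(a)$, and $d_{B_\ell(a)}(f,f')\le\eta$, then $|F(a)-F'(a)|_{F(a)}\le\tau$.
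\end{proposition}

\begin{proof}
Otherwise there are counterexamples $F_k,F_k'$ with $a=0$, $\eta=1/k$ and $\ell=k$. They define holomorphic maps $\Phi_k$ from $\C^n$ to the complex manifold $Y=(U\times U)/\T$, where $\T$ acts diagonally. Fix a ball. By \eqref{eq: gauge}, after multiplying $F_k$ and $F_k'$ by a common factor $e^{-h_k}$, both map this ball into a compact subset of $U$ independent of $k$. By Montel's theorem and a diagonal argument, a subsequence of $\Phi_k$ converges locally uniformly to a holomorphic map $\Phi:\C^n\to Y$.

The image of $\Phi$ lies over the diagonal of $X\times X$. This part of $Y$ is isomorphic to $X\times\T$ through $[x,tx]\mapsto([x],t)$. So $\Phi$ defines a holomorphic map $t:\C^n\to\T$. The bound on $\psi(F_k)-\psi(F_k')$ gives $|t_i|\le e^2$, and $t$ is constant by Liouville's theorem. Moreover $t=1$ at some point of $B_L(0)$, hence everywhere. The continuous function $[x,x']\mapsto|x-x'|_x$ on $Y$ therefore vanishes at $\Phi(0)$. But it exceeds $\tau$ at each $\Phi_k(0)$, a contradiction.
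\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: lower}, assuming Proposition \ref{prop: entire}]
Fix a lift $F$ of $f$. For a holomorphic map $S:\C^n\to\C^m$ put $\norm{S}=\sup_z|S(z)|_{F(z)}$. If $\norm{S}\le\delta_0$, then $f_S=[F+S]$ is a holomorphic map to $X$ by \eqref{eq: T1}.

Given $a\in\C^n$, multiply $F$ and $S$ by the factor $e^{-h}$ of \eqref{eq: gauge} for $B_1(a)$. Then $F$ maps this ball into a fixed compact subset of $U$, and $|S|\le C\norm{S}$ on it. Cauchy's estimates give $|df_S|(a)\le|df|(a)+C\norm{S}$. Since $\sup|df|<1$, there is $0<\delta\le\delta_0$ such that $f_S\in\M$ whenever $\norm{S}\le\delta$. The map $S\mapsto f_S$ is continuous by \eqref{eq: T2}.

Fix $0<\varepsilon<1$ and $L\ge1$, and let $R$ be large. If $H_i(f)$ is positive definite, let $V_i$ be the space given by Proposition \ref{prop: entire} for $\varphi_i=\psi_i\circ F$. Otherwise put $V_i=0$. Let $V$ consist of the $S\in V_1\oplus\dots\oplus V_m$ that vanish on $L\mathbb{Z}^{2n}\cap Q_R$. Then
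\[ \dim_\C V\ge(1-\varepsilon)\sigma(f)R^{2n}-m(R/L+1)^{2n}, \]
and $\norm{S}\le2\sup_{Q_R}|S|_F$ on $V$. Let $B$ be the closed $\delta$-ball of $V$.

Take $\eta,\ell$ from Proposition \ref{prop: rigidity} for the parameters $\sqrt{2n}L$ and $\tau=\delta/6$. They do not depend on $R$. Put $\Lambda=[-\ell,R+\ell]^{2n}$, and suppose that $S,S'\in B$ satisfy $d_\Lambda(f_S,f_{S'})\le\eta$. Every point of $Q_R$ lies within $\sqrt{2n}L$ of a point where $S=S'=0$. Proposition \ref{prop: rigidity}, applied to $F+S$ and $F+S'$, gives $|S-S'|_{F+S}\le\tau$ on $Q_R$. By \eqref{eq: T1} we get $|S-S'|_F\le e\tau$ on $Q_R$, and so $\norm{S-S'}\le2e\tau<\delta$. Now \eqref{eq: ball} yields
\[ \widim_\eta(\M,d_\Lambda)\ge\widim_{2e\tau}(B,\norm{\cdot})=2\dim_\C V. \]
Dividing by $\vol\Lambda$ and letting $R\to\infty$, we obtain
\[ \dim(\M:\C^n)\ge2(1-\varepsilon)\sigma(f)-2mL^{-2n}. \]
Finally let $\varepsilon\to0$ and $L\to\infty$.
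\end{proof}

\section{Bounded entire functions: proof of Proposition \ref{prop: entire}}\label{sec: entire}

In this section $q=q_H$ and $E(r)=\{q\le r^2/2\}$. The function $h$ of Lemma \ref{lem: quadratic} changes with the scale, so we first need a way to pass from one scale to all larger ones.

\begin{lemma}\label{lem: extension}
Let $\gamma>0$. For all large $r$ there is a linear map $s\mapsto\tilde s$, from functions holomorphic near $E(r)$ to entire functions, such that
\[ \max\Big(\sup_{E(r)}|\tilde s-s|e^{-\varphi},\ \sup_{\C^n\setminus E(r)}|\tilde s|e^{-\varphi}\Big)\le e^{\gamma r^2}\sup_{\partial E(r)}|s|e^{-\varphi}. \]
\end{lemma}

\begin{proof}
Put $\delta=\min(1/20,\gamma/4)$ and $r_k=2^kr$. If $r$ is large, Lemma \ref{lem: quadratic} gives for every $k\ge0$ a holomorphic function $h_k$ near $E(r_{k+1})$ with $|\varphi-\re h_k-q|\le\delta r_k^2$ on $E(r_{k+1})$. Starting from $s_0=s$, define $s_{k+1}=e^{h_k}p_k$, where $p_k$ is the Taylor polynomial of $e^{-h_k}s_k$ at $0$ of degree $\lfloor r_k^2\rfloor$. Put
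\[ b_k=e^{3\delta r_k^2}\sup_{\partial E(r_k)}|s_k|e^{-\varphi}. \]

On $\partial E(r_k)$, each homogeneous part of $e^{-h_k}s_k$ is bounded by the maximum of $|e^{-h_k}s_k|$ there. So $p_k$ and $e^{-h_k}s_k-p_k$ are bounded on $\partial E(r_k)$ by $r_k^2+2$ times this maximum, and $r_k^2+2\le e^{\delta r_k^2}$ for large $r$. Apply Lemma \ref{lem: Schwarz}(i) to the remainder and Lemma \ref{lem: Schwarz}(ii) to $p_k$. We get
\begin{align*}
|s_{k+1}-s_k|e^{-\varphi}&\le b_k&&\text{on }E(r_k),\\
|s_{k+1}|e^{-\varphi}&\le e^{-r_k^2I(t)}b_k&&\text{on }\partial E(tr_k)\quad(1\le t\le2).
\end{align*}
Since $I(2)>0.8$ and $12\delta\le0.6$, the case $t=2$ gives
\[ b_{k+1}\le e^{(12\delta-I(2))r_k^2}b_k\le b_k/2 \]
for large $r$. Hence $s_k$ converges locally uniformly to an entire function $\tilde s$, which depends linearly on $s$. On $E(r)$ we have $|\tilde s-s|e^{-\varphi}\le\sum_lb_l\le2b_0$. On $E(r_{k+1})\setminus E(r_k)$ we have $|\tilde s|e^{-\varphi}\le\sum_{l\ge k}b_l\le2b_0$. It remains to note that $2e^{3\delta r^2}\le e^{\gamma r^2}$ for large $r$.
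\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: entire}]
By Vitali's covering theorem, the interior of $Q_1$ contains disjoint ellipsoids $a_j+E(r_j)$, $1\le j\le J$, of total volume greater than $1-\varepsilon$. Choose $\lambda>1$ such that the ellipsoids $a_j+E(\lambda r_j)$ are still disjoint and contained in $Q_1$. Choose $A$ with $Q_1$ in the interior of $E(A)$, and put $c=\frac12I(\lambda)\min_jr_j^2$.

For large $R$ there is a holomorphic $h$ near $E(AR)$ with $|\varphi-\re h-q|\le cR^2/2$ on $E(AR)$. Let $l_j$ be an affine holomorphic function with $\re l_j(z)=q(z)-q(z-Ra_j)$. For polynomials $p_j$ of degree at most $(Rr_j)^2$, put
\[ s_j(z)=e^{h(z)+l_j(z)}p_j(z-Ra_j),\qquad s=\sum_js_j,\qquad\nu=\max_j\sup_{E(AR)}|s_j|e^{-\varphi}. \]
By Lemma \ref{lem: Schwarz}(ii), at the points of $E(AR)$ outside $Ra_j+E(\lambda Rr_j)$ we have
\[ |s_j|e^{-\varphi}\le e^{cR^2-R^2r_j^2I(\lambda)}\nu\le e^{-cR^2}\nu. \]
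These ellipsoids are disjoint and lie in $Q_R$. Therefore, with $\kappa=Je^{-cR^2}$,
\[ \sup_{E(AR)}|s|e^{-\varphi}\le(1+\kappa)\nu,\quad\sup_{Q_R}|s|e^{-\varphi}\ge(1-\kappa)\nu,\quad\sup_{\partial E(AR)}|s|e^{-\varphi}\le\kappa\nu. \]
Apply Lemma \ref{lem: extension} with $r=AR$ and $\gamma=c/(2A^2)$. The error in that lemma is at most $Je^{-cR^2/2}\nu$. So for large $R$, independently of the $p_j$,
\[ \sup_{\C^n}|\tilde s|e^{-\varphi}\le\tfrac43\nu,\qquad\sup_{Q_R}|\tilde s|e^{-\varphi}\ge\tfrac23\nu. \]
Thus the linear map $(p_j)\mapsto\tilde s$ is injective, and its image $V$ satisfies (ii). Condition (i) follows from \eqref{eq: count}.
\end{proof}

\section{Counting Brody maps: proof of Theorem \ref{thm: upper}}

Put $\sigma=\sigma_n(X)$ and $A=2\sqrt{2n}$. For $f\in\M$ with lift $F$, let $\mathcal{A}_R(F)$ be the Banach space of holomorphic maps $S:\{|z|<AR\}\to\C^m$ for which $\norm{S}=\sup|S|_F$ is finite. The main step is the following estimate, which is uniform over all Brody maps, regular or not.

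\begin{proposition}\label{prop: width}
For every $\varepsilon>0$ there are $c,R_0>0$ with the following property. For all $R\ge R_0$ and every lift $F$ of a map in $\M$, there is a closed subspace $W\subset\mathcal{A}_R(F)$ of complex codimension at most $(\sigma+\varepsilon)R^{2n}$ such that
\[ \sup_{Q_R}|S|_F\le e^{-cR}\norm{S}\qquad(S\in W). \]
\end{proposition}

\subsection{Vanishing conditions}
A \emph{vanishing condition} on a function requires it to vanish to a given order at a given point. Its \emph{cost} is the number of Taylor coefficients that are set to zero. Multiplying the function by $e^h$ does not affect such a condition.

\begin{lemma}\label{lem: cube}
Given a Hermitian matrix $H$ and $\varepsilon>0$, there are $\delta,r_0>0$ with the following property. Let $Q$ be a cube of side $r\ge r_0$. Suppose $|\varphi-\re h-q_H|\le\delta r^2$ on $Q^r$, where $h$ is holomorphic near $Q^r$. Then there are vanishing conditions at points of $Q^r$, of total cost at most $(\detp H+\varepsilon)r^{2n}$, such that every $s$ holomorphic near $Q^r$ and satisfying them obeys
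\[ \sup_Q|s|e^{-\varphi}\le\tfrac12\sup_{Q^r}|s|e^{-\varphi}. \]
\end{lemma}

\begin{proof}
Diagonalizing $H$, we find a positive definite $H'\ge H$ with $\det H'<\detp H+\varepsilon$. Let $E(\cdot)$ denote the ellipsoids of $H'$. By Vitali's theorem and compactness, $Q_1$ can be covered by finitely many small translated ellipsoids of total volume arbitrarily close to $1$. So there are $\lambda<1$ and finitely many ellipsoids $a_j+E(r_j)$, contained in the $1$-neighborhood of $Q_1$, with
\[ Q_1\subset\bigcup_j\big(a_j+E(\lambda r_j)\big),\qquad\det H'\sum_j\vol E(r_j)<\detp H+\varepsilon. \]
Write $Q=b+Q_r$, and require $s$ to vanish to order at least $(rr_j)^2$ at $b+ra_j$ for each $j$. By \eqref{eq: count}, the total cost is as stated when $r$ is large. Apply Lemma \ref{lem: Schwarz}(i) around $b+ra_j$ to $e^{-h-l_j}s$, where $l_j$ is affine and $\re l_j(z)=q_H(z)-q_H(z-b-ra_j)$. This gives the required inequality with $\exp(2\delta r^2-r^2I(\lambda)\min_jr_j^2)$ in place of $1/2$. Take $\delta=\frac14I(\lambda)\min_jr_j^2$ and $r_0$ large.
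\end{proof}

Let $f\in\M$ have lift $F$. We say that a cube $Q$ has \emph{$f$-cost at most $D$ with range $\ell$} if there are vanishing conditions on the components of a $\C^m$-valued map $S$, at points of $Q^\ell$ and of total cost at most $D$, which imply
\[ \sup_Q|S|_F\le\tfrac12\sup_{Q^\ell}|S|_F \]
for all $S$ holomorphic near $Q^\ell$. This does not depend on the lift, and it is compatible with translations.

Every unit cube has $f$-cost at most $C$ with range $\sqrt{2n}$, for every $f$. Indeed, by \eqref{eq: gauge} we may assume $|\psi(F)|\le C$ on the concentric ball of radius $\sqrt{2n}$. If $S$ vanishes to order $k$ at the center, the Schwarz lemma gives the factor $e^{2C}2^{-k}$, and a fixed $k$ suffices.

\begin{proof}[Proof of Proposition \ref{prop: width}]
Fix $0<\varepsilon<1/4$. We prove the codimension bound $(\sigma+C\varepsilon)(1+3\varepsilon)^{2n}R^{2n}$, which is enough. Call a cube of side $r$ \emph{good for $f$} if it has $f$-cost at most $(\sigma+\varepsilon)r^{2n}$ with range $r$. For an integer $k\ge0$, let $O_k\subset\M$ be the interior of the set of $f$ for which every cube of side $2^k$ containing the origin is good.

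\emph{Step 1: a regular map $f$ lies in $O_k$ for large $k$.} Take $\delta,r_0$ for which Lemma \ref{lem: cube} holds for all the matrices $H_i(f)$, with $\varepsilon/m$ in place of $\varepsilon$. Let $r=2^k\ge r_0$ be large. By Lemma \ref{lem: quadratic}, each $\psi_i\circ F$ is within $\delta r^2/2$ of a function $\re h_i+q_{H_i(f)}$ on $B_{Ar}(0)$. Let $f'$, with lift $F'$, be sufficiently close to $f$ in $\M$. Then $f'^*\theta_i-f^*\theta_i$ is as small as we like on $B_{2Ar}(0)$. By Lemma \ref{lem: potential}, $\psi_i\circ F'$ is within $\delta r^2$ of a function $\re h_i'+q_{H_i(f)}$ on $B_{Ar}(0)$. This ball contains $Q^r$ for every cube $Q$ of side $r$ containing $0$. By Lemma \ref{lem: cube} and $\sigma(f)\le\sigma$, all these cubes are good for $f'$.

\emph{Step 2: uniformity.} Let $Z_K=\M\setminus(O_0\cup\dots\cup O_K)$. These sets are closed and decreasing. We claim that for some $K$,
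\begin{equation}\label{eq: uniform}
\mu_{f,\Lambda}(Z_K)\le\varepsilon\quad\text{for all $f\in\M$ and all cubes $\Lambda$ of side at least $K$}.
\end{equation}
If not, choose a counterexample $(f_K,\Lambda_K)$ for each $K$, and let $\mu$ be a weak limit of a subsequence of $\mu_{f_K,\Lambda_K}$. It is invariant. Each $Z_J$ is closed and contains $Z_K$ for $K\ge J$, so $\mu(Z_J)\ge\varepsilon$. Hence $\mu(\bigcap_JZ_J)\ge\varepsilon$. By Step 1 this intersection contains no regular map, which contradicts Lemma \ref{lem: ergodic}.

\emph{Step 3: tiling.} Fix $K$ as in \eqref{eq: uniform}. For large $R$, choose a multiple $T$ of $2^K$ between $(1+2\varepsilon)R$ and $(1+3\varepsilon)R$, and put $\Lambda=[-\varepsilon R,T-\varepsilon R]^{2n}$. Subdivide $\Lambda$ dyadically into cubes of sides $2^K,2^{K-1},\dots,1$. Among the dyadic cubes that are good for $f$, the maximal ones have disjoint interiors. Their total cost is at most $(\sigma+\varepsilon)T^{2n}$.

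The rest of $\Lambda$ is a union of unit cubes. If $a$ is an interior point of one of them, no dyadic cube containing $a$ is good, so $f(\cdot+a)\in Z_K$. By \eqref{eq: uniform} there are at most $\varepsilon T^{2n}$ such unit cubes, and their total cost is at most $C\varepsilon T^{2n}$.

Let $W\subset\mathcal{A}_R(F)$ be defined by the vanishing conditions of all these cubes. Its codimension is at most $(\sigma+C\varepsilon)T^{2n}$. There is $\ell$, depending only on $K$ and $n$, such that
\[ |S(z)|_{F(z)}\le\tfrac12\sup_{B_\ell(z)}|S|_F\qquad(S\in W,\ z\in\Lambda). \]
Here $\Lambda^\ell\subset\{|z|<AR\}$ because $R$ is large. Since $\Lambda$ contains the $\varepsilon R$-neighborhood of $Q_R$, we can iterate this inequality $\lfloor\varepsilon R/\ell\rfloor$ times starting from any $z\in Q_R$. This proves the proposition.
\end{proof}

\subsection{The entropy estimate}
We use Proposition \ref{prop: width} at the very fine scale $e^{-cR}$. At this scale the following crude bound for the number of possible weights is negligible.

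\begin{lemma}\label{lem: crude}
For $R\ge1$ and $0<\eta<1/2$,
\[ \log\#(\M,d_{B_R(0)},\eta)\le CR^{2n}|\log\eta|^{n+1}. \]
\end{lemma}

\begin{proof}
Fix a finite atlas of $X$ and $r_1>0$ such that every Brody map sends every polydisc of radius $2r_1$ into a fixed compact part of one of the charts. On the concentric polydisc of radius $r_1$, its Taylor series in that chart converges geometrically. So the map is determined there to accuracy $\eta$ by the chart and by $C|\log\eta|^n$ bounded coefficients, each given to accuracy $\eta^C$. This leaves $\exp(C|\log\eta|^{n+1})$ possibilities. The ball $B_R(0)$ is covered by $CR^{2n}$ polydiscs of radius $r_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: upper}]
Fix $\varepsilon>0$, take $c$ from Proposition \ref{prop: width}, let $R$ be large, and put $\eta=e^{-cR}$. By Lemma \ref{lem: crude}, $\M$ is covered by $\exp(CR^{2n}(\log R)^{n+1})$ sets of diameter at most $R^{-3}$ with respect to $d_{B_{2AR+1}(0)}$. Let $\mathcal{N}$ be one of these sets, and fix $f\in\mathcal{N}$ with a lift $F$.

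For $g\in\mathcal{N}$, Cauchy's estimates in local charts give $|g^*\theta_i-f^*\theta_i|\le CR^{-3}$ on $B_{2AR}(0)$. By Lemma \ref{lem: potential}, $g$ has a lift $F_g$ near $B_{AR}(0)$ with
\[ |\psi(F_g)-\psi(F)|\le CR^{-1}\le1\quad\text{on }B_{AR}(0). \]
In particular $F_g\in\mathcal{A}_R(F)$ and $\norm{F_g}\le C$.

Let $W$ be given by Proposition \ref{prop: width}. The normed space $\mathcal{A}_R(F)/W$ has real dimension at most $2(\sigma+\varepsilon)R^{2n}$. By volume comparison, its ball of radius $C$ is covered by at most $(C/\eta)^{2(\sigma+\varepsilon)R^{2n}}$ sets of diameter $\eta$. Suppose the classes of $F_g$ and $F_{g'}$ lie in the same set. Then $F_g-F_{g'}=S+S'$ with $S\in W$ and $\norm{S'}\le2\eta$, and so $\norm{S}\le C$. It follows that $|F_g-F_{g'}|_F\le C\eta$ on $Q_R$. By \eqref{eq: T2}, $d_{Q_R}(g,g')\le C\eta$.

Summing over the sets $\mathcal{N}$ and using \eqref{eq: tiling}, we obtain
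\[ \mathcal{S}(Ce^{-cR})\le C(\log R)^{n+1}+2(\sigma+\varepsilon)(cR+C) \]
for all large real $R$. Hence $\limsup_{\eta\to0}\mathcal{S}(\eta)/|\log\eta|\le2(\sigma+\varepsilon)$. Let $\varepsilon\to0$.
\end{proof}

\section{The Riemann sphere: proof of Theorem \ref{thm: two thirds}}\label{sec: sphere}

A Brody curve $f:\C\to\C P^1$ is \emph{non-degenerate} if no limit of its translates is constant. Equivalently, $\sup_{B_{R_1}(a)}|df|$ is bounded below by a positive constant, uniformly in $a$, for some $R_1$ \cite[Definition-Lemma 1.3]{MT}. We use the following theorem of Matsuo and Tsukamoto \cite[Theorem 1.7]{MT}: if $\sup|df|<1$ and $\varepsilon>0$, then some non-degenerate Brody curve has energy density at least $\rho(f)-\varepsilon$. Since $f(cz)$ has energy density $c^2\rho(f)$, it suffices to prove $\rho(f)\le2/3$ for non-degenerate $f$.

Fix such an $f$. In this section constants $C$ may depend on $f$, and integrals over subsets of $\C$ are taken with respect to Lebesgue measure. Let $Z$ be the set of critical points of $f$, and let $k_a\ge2$ be the local degree at $a\in Z$. The function $w=-\log|df|$ is non-negative. From $|df|=|f'|/(\sqrt\pi(1+|f|^2))$ we get
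\begin{equation}\label{eq: Liouville}
\Delta w=4\pi|df|^2-2\pi\sum_{a\in Z}(k_a-1)\delta_a.
\end{equation}
We measure lengths on $\C P^1$ in the metric of the unit sphere. Its pull-back by $f$ is $4\pi|df|^2|dz|^2$.

\subsection{The distance to the critical points}

\begin{lemma}\label{lem: nondegenerate}
(i) The integrals of $w$ and $|\nabla w|$ over unit discs are uniformly bounded.

\noindent(ii) There is $L>0$ such that every path in $\C$ whose image under $f$ has length at most $\pi$ has Euclidean diameter at most $L$.
\end{lemma}

\begin{proof}
(i) We may assume $R_1\ge3$. By \eqref{eq: Liouville}, the function $w-\pi|z-a|^2$ is superharmonic. It is at least $-C$ on $B_{3R_1}(a)$, and at most $C$ at some point of $B_{R_1}(a)$. The mean value inequality at that point bounds its $L^1$-norm on $B_3(a)$. This bounds its Riesz mass on $B_2(a)$. The Riesz decomposition then bounds the $L^1$-norm of its gradient on $B_1(a)$.

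(ii) It suffices to bound below the length of the image of a path joining a point $a$ to the circle $|z-a|=1$, uniformly in $a$. If there were no such bound, some limit $f_\infty$ of translates of $f$ would take the value $f_\infty(0)$ on every circle $|z|=t\le1$. Then $f_\infty$ would be constant.
\end{proof}

By (ii), the pulled-back length metric on $\C$ is complete and locally compact. Let $r(z)\in[0,\infty]$ be the distance from $z$ to $Z$ in this metric, and put
\[ x(z)=\sin^2\big(\tfrac12\min(r(z),\pi/3)\big)\in[0,1/4]. \]
If $0<r(z)<\pi/3$, there is a shortest path from $z$ to $Z$. It meets $Z$ only at its endpoint $a$, and $f$ maps it onto a great circle arc of length $r(z)$.

Let $\Lambda$ be a square of side $R\ge2$, and put $\mathcal{E}=\int_\Lambda|df|^2$.

\begin{lemma}\label{lem: area}
For $0<t<1/4$,
\[ \int_{\Lambda\cap\{x\le t\}}|df|^2\le4t(\mathcal{E}+CR). \]
\end{lemma}

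\begin{proof}
Let $z\in\Lambda$ with $0<x(z)\le t$, and let $a$ be as above. Then $a\in\Lambda^L$, and $f(z)$ lies in the spherical cap of $\omega$-area $t$ centered at $f(a)$. The point $z$ is the endpoint of a lift of the shortest arc from $f(a)$ to $f(z)$, which starts at $a$ and meets $Z$ nowhere else. A given arc has at most $k_a$ such lifts. By the area formula, the integral is at most
\[ t\sum_{a\in Z\cap\Lambda^L}k_a\le2t\sum_{a\in Z\cap\Lambda^L}(k_a-1). \]
Test \eqref{eq: Liouville} against a cut-off function that equals $1$ on $\Lambda^L$, is supported in $\Lambda^{L+1}$, and has bounded second derivatives. By Lemma \ref{lem: nondegenerate}(i), this gives $\sum_{a\in Z\cap\Lambda^L}(k_a-1)\le2\mathcal{E}+CR$.
\end{proof}

\subsection{Comparison with $z^2$}
The following functions on $(0,1)$ are modeled on the map $z\mapsto z^2$:
\[ \Phi(t)=\frac{3\sqrt3}{4}\sqrt{\frac{t}{1-t}},\qquad g(t)=\frac{\Phi'(t)}2=\frac{3\sqrt3}{16}\,t^{-1/2}(1-t)^{-3/2}. \]
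We put $\Phi(0)=0$. Direct calculation gives
\begin{equation}\label{eq: identities}
t(1-t)\Phi'=\frac\Phi2,\qquad\frac{g'}{g}=-\frac{1-4t}{2t(1-t)},\qquad g(1/4)=1,\qquad\Phi(1/4)=\frac34.
\end{equation}

\begin{lemma}\label{lem: Laplacian}
The function $|df|^2g(x)$ is locally bounded, and $\Delta(\Phi\circ x)\le4\pi|df|^2g(x)$ in the sense of distributions on $\C$.
\end{lemma}

\begin{proof}
For a point $p$ of the unit sphere, put $y_p=\sin^2(\operatorname{dist}(p,\cdot)/2)$. The spherical Laplacian of $\Phi(y_p)$ is $(t(1-t)\Phi')'$ evaluated at $t=y_p$. By \eqref{eq: identities} this equals $g(y_p)$.

Suppose $0<r(z_0)<\pi/3$, and take a shortest path from $z_0$ to a point $a\in Z$. The map $f$ is locally invertible along this path except at $a$, and it has the form $\zeta\mapsto\zeta^{k_a}$ near $a$. So for $z$ near $z_0$, the shortest arc from $f(z)$ to $f(a)$ lifts to a path from $z$ to $a$. Hence $\Phi\circ x\le\Phi\circ y_{f(a)}\circ f$ near $z_0$, with equality at $z_0$. The right-hand side is smooth near $z_0$, and its Laplacian at $z_0$ is $4\pi|df|^2g(x)$. If $r(z_0)\ge\pi/3$, the constant $\Phi(1/4)$ touches $\Phi\circ x$ from above at $z_0$.

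Thus the inequality holds in the barrier sense on $\C\setminus Z$, where its right-hand side is locally Lipschitz. Subtracting a local solution of the corresponding Poisson equation and applying Calabi's maximum principle \cite{Calabi}, we see that it holds there in the sense of distributions.

Near $a\in Z$ we have $x=y_{f(a)}\circ f\asymp|z-a|^{2k_a}$. So $|df|^2g(x)=O(|z-a|^{k_a-2})$ is bounded. Isolated points are removable for bounded superharmonic functions, so the inequality extends across $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: two thirds}]
Let $0\le\chi\le1$ be a smooth function supported in $\Lambda$. We take it equal to $1$ at distance at least $1$ from $\partial\Lambda$, with first and second derivatives bounded independently of $\Lambda$. Test Lemma \ref{lem: Laplacian} against $\chi w\ge0$. This is justified by mollification, because $\Phi\circ x$ is continuous and $\Delta(\chi w)$ is a finite measure. The point masses in \eqref{eq: Liouville} contribute nothing, since $\Phi\circ x=0$ on $Z$. The terms containing derivatives of $\chi$ are $O(R)$ by Lemma \ref{lem: nondegenerate}(i). Therefore
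\begin{equation}\label{eq: tested}
\int\chi|df|^2g(x)\,w\ge\int\chi|df|^2\Phi(x)-CR.
\end{equation}
The convexity of the exponential function gives, outside $Z$,
\[ 1=|df|^2e^{2w}\ge|df|^2g(x)\big(1-\log g(x)+2w\big). \]
Multiply by $\chi$, integrate, and use \eqref{eq: tested}. With $\Psi=g-g\log g+2\Phi$, we obtain
\begin{equation}\label{eq: main sphere}
R^2\ge\int\chi|df|^2\Psi(x)-CR.
\end{equation}

On $(0,1/4)$ we have $g>1$ and $g'<0$, so $\Psi'=-g'\log g+4g>0$. Also $t\Psi(t)\to0$ as $t\to0$, and $t\Psi'(t)$ is integrable. Write $\Psi(x)=\Psi(1/4)-\int_x^{1/4}\Psi'(t)\,dt$ and apply Lemma \ref{lem: area}. This gives
\begin{align*}
\int\chi|df|^2\Psi(x)&\ge\mathcal{E}\left(\Psi(1/4)-4\int_0^{1/4}t\Psi'(t)\,dt\right)-CR\\
&=4\mathcal{E}\int_0^{1/4}\Psi(t)\,dt-CR.
\end{align*}
Two integrations by parts, using \eqref{eq: identities}, show that
\[ \int_0^{1/4}g\log g\,dt=-\int_0^{1/4}\frac\Phi2\cdot\frac{g'}{g}\,dt=\int_0^{1/4}(1-4t)g\,dt=2\int_0^{1/4}\Phi\,dt. \]
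Hence $\int_0^{1/4}\Psi\,dt=\int_0^{1/4}g\,dt=\Phi(1/4)/2=3/8$. Now \eqref{eq: main sphere} becomes
\[ \int_\Lambda|df|^2\le\tfrac23R^2+CR, \]
with $C$ independent of the square $\Lambda$. Thus $\rho(f)\le2/3$.
\end{proof}

\end{document}
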